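# The Fock expansion converges: analytic structure of Coulomb wave functions at all collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1954 Fock proposed that the eigenfunctions of helium are series in $r^k(\log r)^p$, where $r$ is the hyperradius. We prove that every eigenfunction of every atom equals such a series on the whole configuration space. We also describe Coulomb wave functions near arbitrary collisions, including nested and simultaneous ones. They are locally analytic functions of explicit algebraic variables and of the quantities $r_K^2\log r_K$, where $r_K$ is the distance to a multiple-collision subspace $K$.

## 1. Introduction

Let $d\ge3$. A *plane* means an affine subspace of $\mathbb R^d$ of codimension 3. For an affine subspace $L$, let $z_L(x)$ be $x$ minus its orthogonal projection onto $L$, and put $r_L=|z_L|$. Given a finite set $\mathcal Y$ of planes and complex constants $c_0,c_Y$, we study solutions $\psi\in H^1_{\rm loc}(\Omega)$ of

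$$\Delta\psi=\Big(c_0+\sum_{Y\in\mathcal Y}\frac{c_Y}{r_Y}\Big)\psi \tag{1}$$

in an open set $\Omega$. This covers the Schrödinger equation of any atom or molecule with fixed nuclei. After mass scaling, it covers any finite system of charged particles. No symmetry of $\psi$ is assumed.

### Previous results

Bartlett [Ba] and Fock [Fo] proposed logarithmic expansions for helium. Demkov and Ermolaev [DE] extended the formal expansion to more particles.

The formal series contains infinitely many free constants. For helium $S$-states and suitable constants, Macek [Ma] proved convergence in the mean for small $r$, and Morgan [Mo] proved pointwise convergence for all $r$. See also Leray [Le]. These results construct solutions, at any energy and with no condition at infinity. Morgan left open whether the square-integrable eigenfunctions are among them. To my knowledge this has remained open, even for the helium ground state.

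For actual solutions, the best results I know are the following.

* **At arbitrary collisions, the structure is known to finite order.** Solutions are locally Lipschitz [Ka], and their leading terms are described in [HHSt]. Fournais, M. and T. Hoffmann-Ostenhof and Sørensen [FHHS1] proved that $\psi=e^{F_2+F_3}\phi$ with explicit $F_2,F_3$ and $\phi\in C^{1,1}$. The Barron regularity of such quotients is studied in [E, MY].
* **On exactly one plane $Y$, the structure is known completely.** There $\psi=\psi_1+r_Y\psi_2$ with $\psi_1,\psi_2$ analytic [FHHS2]. See also [FFS].
* **Derivatives of all orders satisfy weighted estimates** [ACN, AMN, FS]. These estimates do not give an expansion.

### New results

Let $S$ be the unit sphere of $\mathbb R^d$.

**Theorem 1.** *Let $\psi$ solve (1) and let $x_0\in\Omega$. Let $R\in(0,\infty]$ be the distance from $x_0$ to the union of $\partial\Omega$ and the planes not containing $x_0$.*

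*(a) There are unique functions $\psi_{kp}\in\operatorname{Lip}(S)$ such that*

$$\psi(x_0+r\omega)=\sum_{k=0}^\infty\ \sum_{p=0}^{\lfloor k/2\rfloor}r^k(\log r)^p\,\psi_{kp}(\omega),\qquad 0<r<R,\ \omega\in S, \tag{2}$$

*and, for all $0<\rho<R$ and $\varepsilon>0$,*

$$\|\psi_{kp}\|_{\operatorname{Lip}(S)}\le C_{\rho,\varepsilon}\,\rho^{-k}\varepsilon^p/p!.$$

*In particular, (2) converges absolutely and uniformly for $0<r\le\rho<R$.*

*(b) Suppose that $\Omega=\mathbb R^d$, that all planes contain $x_0$, and that $\psi\in L^2(\mathbb R^d)$. This holds for every bound state of every atom, with $x_0=0$. Then $R=\infty$ and*

$$\|\psi_{kp}\|_{\operatorname{Lip}(S)}\le \frac{C^{k+1}}{p!\,\sqrt{k!}}.$$

By uniqueness, the $\psi_{kp}$ inherit the rotational symmetries of $\psi$. For helium $S$-states, (2) is therefore exactly Fock's series, and Morgan's question has a positive answer.

The radius $R$ cannot be enlarged in general: expand $e^{-|x|}$ about $x_0\ne0$ in $\mathbb R^3$ and follow the ray through the origin. The logarithms cannot be omitted either. For atoms with at least two electrons, $\psi(0)\neq0$ implies $\psi_{2,1}\ne0$ by [FHHS1].

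The coefficients $\psi_{kp}$ are themselves singular where subclusters collide. The next theorem resolves all these singularities. Fix $x_0$ and let $\mathcal Y_0$ be the set of planes through it. Let $\mathcal L$ be the set of intersections of nonempty subfamilies of $\mathcal Y_0$, and let $\mathcal M=\mathcal L\setminus\mathcal Y_0$ be the set of multiple-collision subspaces. For $x\notin\Sigma:=\bigcup\mathcal Y_0$, put

$$\Theta(x)=\Big(x,\ (r_L)_{L\in\mathcal L},\ \Big(\frac{z_K}{r_K}\Big)_{K\in\mathcal M},\ \Big(\frac{r_L}{r_K}\Big)_{K\in\mathcal M,\ L\in\mathcal L,\ L\supsetneq K}\Big),\qquad \Lambda(x)=\big(r_K^2\log r_K\big)_{K\in\mathcal M}.$$

The map $\Theta$ is semialgebraic and bounded near $x_0$. Let $\mathcal F$ be the compact set of its limit points as $x\to x_0$. A point of $\mathcal F$ records the directions and relative sizes with which the clusters collapse.

**Theorem 2.** *Let $\psi$ solve (1) and let $x_0\in\Omega$. For every $b\in\mathcal F$ there is a function $F_b$, holomorphic near $(b,0)$, such that*

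$$\psi(x)=F_b\big(\Theta(x),\Lambda(x)\big)$$

*whenever $x\notin\Sigma$ and $\Theta(x)$ is sufficiently close to $b$. Finitely many of these formulas cover all $x\notin\Sigma$ near $x_0$.*

For helium, this says that near the triple collision $\psi$ is locally a convergent power series in

$$r,\qquad r^2\log r,\qquad x/r,\qquad |x_1|/r,\qquad |x_2|/r,\qquad |x_1-x_2|/r.$$

The case of a single plane is the theorem of [FHHS2].

**Corollary 3.** *On each closed ball in $\Omega$, the functions $\operatorname{Re}\psi$ and $\operatorname{Im}\psi$ are definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. In particular, the nodal set of $\psi$ in that ball is a finite union of connected analytic submanifolds.*

### Method

We use the idea of Ammann and Nistor [AN] for polyhedral domains. They send the singular set to infinity by a conformal change of metric, and use dilations to reduce weighted regularity to uniform estimates at unit scale. Their nested polar coordinates are the model for $\Theta$. In [ACN, AMN] this idea gave weighted Sobolev regularity for (1).

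Two further steps turn it into a convergence proof.

1. On the cylinder $(\mathbb R^d\setminus0,\ r^{-2}dx^2)$ we use Kondratiev's Mellin transform [Ko] and let the weight exponent $k$ tend to infinity. At weight $k$, the Coulomb potential is a perturbation of size $O(k^{-1/2})$.
2. The dilates of a solution extend to a holomorphic family of solutions of equations of the same type. Near a suitable point of the unit sphere, this family involves fewer planes. This permits an induction.

## 2. Two estimates

We use Hardy's inequality $\|\varphi/r_Y\|_{L^2}\le2\|\nabla\varphi\|_{L^2}$ on $\mathbb R^d$ freely. The first lemma is Kato's estimate, proved as in [HHS].

**Lemma 4.** *Let $V=a_0+\sum_Ya_Y/r_Y$ on a ball $B_2$ of radius 2, with $\|a_0\|_\infty+\sum\|a_Y\|_{C^2}\le A$. Every $H^1$ solution of $\Delta u=Vu$ satisfies*

$$\|u\|_{\operatorname{Lip}(B_1)}\le C(d,|\mathcal Y|,A)\,\|u\|_{L^2(B_2)}.$$

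*Proof.* Absorb into $a_0$ the planes at distance at least 1 from $B_2$. Put $J=\frac12\sum a_Yr_Y$. Since $\Delta r_Y=2/r_Y$, the functions $J$, $\nabla J$ and $\Delta J-V$ are bounded. The function $\varphi=e^{-J}u$ solves

$$\Delta\varphi+2\nabla J\cdot\nabla\varphi+(\Delta J-V+\nabla J\cdot\nabla J)\varphi=0.$$

The coefficients are bounded. Caccioppoli's inequality and iterated interior $W^{2,q}$ estimates bound $\varphi$ in $C^1(B_1)$. ∎

From now on $\|\cdot\|$ is the norm of $L^2(S)$, and $\Pi_\ell$ is the projection onto spherical harmonics of degree $\ell$. The next lemma gains half a derivative over Hardy's inequality.

**Lemma 5.** *If $Y$ is a plane through $0$ and $h$ is a spherical harmonic of degree $\ell$, then*

$$\|h/r_Y\|^2\le(2\ell+d-2)\|h\|^2.$$

*Proof.* Write $x=(z,y)\in\mathbb R^3\times\mathbb R^{d-3}$ with $r_Y=|z|$. Extend $h$ as a homogeneous polynomial. Then $f=he^{-|x|^2/2}$ is an eigenfunction of $-\Delta+|x|^2$ with eigenvalue $2\ell+d$. This eigenspace has the orthogonal basis

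$$|z|^lY_{lm}(z/|z|)\,L_n^{(l+1/2)}(|z|^2)\,e^{-|z|^2/2}\,H_\alpha(y),\qquad 2n+l+|\alpha|=\ell,$$

where $L_n^{(\beta)}$ are Laguerre polynomials and $H_\alpha$ are Hermite functions. Distinct basis elements have distinct $(l,m,\alpha)$. They are therefore also orthogonal with the weight $|z|^{-2}$.

Put $\beta=l+\frac12$. From $L_n^{(\beta)}=\sum_{j\le n}L_j^{(\beta-1)}$ and Laguerre orthogonality, the mean of $|z|^{-2}$ in a basis element is

$$\frac{\int_0^\infty t^{\beta-1}e^{-t}L_n^{(\beta)}(t)^2\,dt}{\int_0^\infty t^{\beta}e^{-t}L_n^{(\beta)}(t)^2\,dt}=\frac{\sum_{j\le n}\Gamma(j+\beta)/j!}{\Gamma(n+\beta+1)/n!}=\frac1\beta\le2.$$

Hence $\int|f|^2|z|^{-2}\le2\int|f|^2$. (This is a form of Kato smoothing for the oscillator; compare [Ch].) Now pass to polar coordinates and use

$$\int_0^\infty r^{2\ell+d-1}e^{-r^2}dr=\Big(\ell+\frac d2-1\Big)\int_0^\infty r^{2\ell+d-3}e^{-r^2}dr.\qquad∎$$

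Suppose that all planes pass through $0$, and put $w=1+\sum_Y1/r_Y\in L^2(S)$. Lemma 5 gives

$$\|w\varphi\|\le C\sum_\ell(\ell+1)^{1/2}\|\Pi_\ell\varphi\|\le C'\|\varphi\|_{H^2(S)}. \tag{3}$$

The inverse of $s(s+d-2)+\Delta_S$ is

$$G(s)=\sum_{\ell\ge0}\frac{\Pi_\ell}{(s-\ell)(s+\ell+d-2)}.$$

On $\operatorname{Re}s>-1$ it is a meromorphic family of operators $L^2(S)\to H^2(S)$, with simple poles at $0,1,2,\dots$. For $0<\varepsilon\le\frac12$ and integers $k\geq 0$, put

$$D_k=\{s:\ |\operatorname{Re}s-k|\le\tfrac12,\ |s-k|\ge\varepsilon\}.$$

On $D_k$ the $\ell$-th denominator has modulus at least $c_\varepsilon(1+|k-\ell|)(1+k+\ell)$, and also at least $|\operatorname{Im}s|^2$. By (3) and the Cauchy–Schwarz inequality,

$$\|wG(s)\varphi\|\le \frac{C_\varepsilon}{\sqrt{k+1}}\sum_\ell\frac{\|\Pi_\ell\varphi\|}{1+|k-\ell|}\le \frac{C'_\varepsilon}{\sqrt{k+1}}\|\varphi\|,\qquad s\in D_k. \tag{4}$$

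The same lower bounds give, on $D_k$,

$$\|G(s)\|_{L^2\to L^2}\le \frac{C_\varepsilon}{k+1+|\operatorname{Im}s|^2},\qquad \|G(s)\|_{L^2\to H^2}\le C_\varepsilon(k+1). \tag{5}$$

## 3. Expansion at one point

In this section all planes pass through $0$, and $V=a_0+\sum_Ya_Y/r_Y$ on the ball $B_R$ about $0$. We assume:

**(H)** Each coefficient $a\in\{a_0,a_Y\}$ is a sum of homogeneous polynomials $a^{(j)}$ of degree $j\ge0$, with $\sup_S|a^{(j)}|\le C_\rho\rho^{-j}$ for every $\rho<R$.

By Markov's inequality, the first two derivatives of the $a^{(j)}$ obey bounds of the same form. With $a_0^{(-1)}=0$, put

$$V_j=a_0^{(j-2)}+\sum_Y\frac{a_Y^{(j-1)}}{r_Y},\qquad W_j=V_j|_S\qquad(j\ge1).$$

Then $V=\sum V_j$, the function $V_j$ is homogeneous of degree $j-2$, and $|W_j|\le C_\rho\rho^{-j}w$.

### Formal solutions

Let $\mathcal E_k$ be the space of finite sums $r^k\sum_p(\log r)^p\varphi_p(\omega)$ with $\varphi_p\in H^2(S)$. Let $\mathcal N$ denote formal differentiation with respect to $\log r$, with $r^k$ held fixed. It commutes with $\Delta$ and with multiplication by each $V_j$.

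A *formal solution with coupling $\gamma\in\mathbb C$* is a sequence $u_k\in\mathcal E_k$, $k\ge0$, such that

$$\Delta u_k=\gamma\sum_{j=1}^kV_ju_{k-j}\quad\text{on }\mathbb R^d\setminus0. \tag{6}$$

If $(u_k)$ is a formal solution, so is $(\mathcal Nu_k)$.

**Lemma 6.**

*(a) Let $\varphi\in\mathcal E_k$. If $\Delta\varphi=0$, then $\varphi$ is a homogeneous polynomial of degree $k$. If $\Delta\varphi=\sum_{j=1}^kV_jh_{k-j}$, where each $h_i$ is a homogeneous polynomial of degree $i$, then $\mathcal N\varphi=0$.*

*(b) Every formal solution satisfies $\mathcal N^pu_k=0$ for $k<2p$.*

*(c) Suppose a formal solution depends holomorphically on its coupling $\gamma$ near $0$, with the $V_j$ fixed. Then $\mathcal N^pu_k$ is divisible by $\gamma^{2p}$.*

*Proof.* (a) Write $\varphi=r^kP(t)$ with $t=\log r$, and $\Delta\varphi=r^{k-2}f(\omega)$. Then

$$(\partial_t+k-\ell)(\partial_t+k+\ell+d-2)\,\Pi_\ell P=\Pi_\ell f.$$

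For $c\ne0$, the operator $\partial_t+c$ preserves the degree of a nonzero polynomial. So for $\ell\ne k$ the polynomial $\Pi_\ell P$ is constant, and it vanishes if $f=0$. Likewise $\Pi_kP$ is constant if $\Pi_kf=0$. This proves the first claim.

For the second claim we check that $\Pi_kf=0$. The terms $a_0^{(j-2)}h_{k-j}$ are polynomials of degree $k-2$. The terms $a_Y^{(j-1)}h_{k-j}/r_Y$ have parity $(-1)^{k-1}$ under $x\mapsto-x$. Both kinds are orthogonal to harmonics of degree $k$.

(b) Suppose $u_k=0$ for $k<m$. Then $\Delta u_m=0$ and $\Delta u_{m+1}=\gamma V_1u_m$. By (a), $\mathcal Nu_k=0$ for $k<m+2$. Iterate, starting from $m=0$.

(c) Write $u_k=\sum_n\gamma^nu_k^{[n]}$. By (b), $u_k^{[n]}\in\mathcal E_k$. Suppose $u_k^{[n]}=0$ for all $k$ and all $n<m$. Then

$$\Delta u_k^{[m]}=0,\qquad \Delta u_k^{[m+1]}=\sum_jV_ju_{k-j}^{[m]}.$$

By (a), every $\mathcal Nu_k$ is divisible by $\gamma^{m+2}$. Iterate. ∎

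### Convergence

**Proposition 7.** *Assume (H), and let $u\in H^1_{\rm loc}(B_R)$ solve $\Delta u=Vu$. There is a formal solution with coupling 1,*

$$u_k=r^k\sum_{p\le k/2}(\log r)^pu_{kp}(\omega),$$

*such that $u=\sum_ku_k$ on $B_R\setminus0$. For all $\rho<R$ and $\varepsilon>0$,*

$$\|u_{kp}\|_{H^2(S)}+\|u_{kp}\|_{\operatorname{Lip}(S)}\le C_{\rho,\varepsilon}\,\rho^{-k}\varepsilon^p/p!. \tag{7}$$

*Suppose also that $u$ and the $a^{(j)}$ depend holomorphically on parameters, and that (H) holds locally uniformly. Then the $u_{kp}$ are holomorphic with values in $H^2(S)\cap C(S)$, and (7) is locally uniform.*

*Proof.* **Step 1: the Mellin transform.** Fix $\rho<\rho_1<\rho_2<R$ and $\varepsilon\le\frac12$. Let $\chi$ be a smooth radial function, equal to 1 for $r\le\rho$ and to 0 for $r\ge\rho_1$. Put $v=\chi u$ and $f=r^2[\Delta,\chi]u$. Both are bounded by Lemma 4, and $f$ is supported in $\rho\le r\le\rho_1$. On the cylinder, with $t=\log r$,

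$$\big(\partial_t^2+(d-2)\partial_t+\Delta_S\big)v=\sum_{j\ge1}e^{jt}W_jv+f.$$

Define

$$M(s)=\int_0^\infty r^{-s}v(r\,\cdot)\frac{dr}r\quad(\operatorname{Re}s<0),\qquad \hat f(s)=\int_0^\infty r^{-s}f(r\,\cdot)\frac{dr}r\quad(s\in\mathbb C).$$

These functions are holomorphic, and

$$\|wM(s)\|\le \frac{C\rho_1^{-\operatorname{Re}s}}{|\operatorname{Re}s|}\quad(\operatorname{Re}s<0),\qquad \|\hat f(s)\|\le C\rho^{-k}\quad(s\in D_k). \tag{8}$$

For $\operatorname{Re}s<0$, both $v$ and the right side of the cylinder equation lie in $L^1(\mathbb R;L^2(S))$ after multiplication by $e^{-st}$. We may therefore apply each $\Pi_\ell$ and take Fourier transforms in $t$. For $-1<\operatorname{Re}s<0$ this gives

$$M(s)=G(s)\Phi(s),\qquad \Phi(s):=\sum_{j\ge1}W_jM(s-j)+\hat f(s). \tag{9}$$

The sum converges in $L^2(S)$ by (8), since $|W_j|\le C\rho_2^{-j}w$.

The function $\Phi(s)$ involves only values of $M$ at least one unit to the left of $s$. By (3), equation (9) thus continues $M$, one strip at a time, to a meromorphic $H^2(S)$-valued function on $\operatorname{Re}s>-1$. Its poles lie in $\{0,1,2,\dots\}$.

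**Step 2: a bound uniform in the weight.** Let $b_k=\sup_{D_k}\|\Phi\|$, and take $s\in D_k$. By (8), the terms of $\Phi(s)$ with $j>k$ contribute at most

$$C\sum_{j>k}\rho_2^{-j}\rho_1^{j-k}\le C'\rho^{-k}.$$

For $j\le k$ we have $s-j\in D_{k-j}$, so (4) applies. Hence

$$\rho^kb_k\le C+C\sum_{j=1}^k\frac{(\rho/\rho_2)^j}{\sqrt{k-j+1}}\;\rho^{k-j}b_{k-j},$$

with $C$ independent of $k$. In particular, every $b_k$ is finite. The sum $\sum_{j\le k}(\rho/\rho_2)^j(k-j+1)^{-1/2}$ tends to zero as $k\to\infty$. So for large $k$,

$$\rho^kb_k\le C+\tfrac12\max_{i<k}\rho^ib_i.$$

It follows that

$$b_k\le C\rho^{-k}\quad\text{for all }k. \tag{10}$$

**Step 3: residues.** By (5) and (10), $\|M(s)\|\le C\rho^{-k}(1+|\operatorname{Im}s|^2)^{-1}$ on $D_k$. Apply Mellin inversion on $\operatorname{Re}s=-\frac12$ and move the contour to $\operatorname{Re}s=n+\frac12$. With $u_k=-\operatorname{Res}_{s=k}r^sM(s)\in\mathcal E_k$, we obtain

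$$\Big\|u(r\,\cdot)-\sum_{k\le n}u_k(r\,\cdot)\Big\|\le C(r/\rho)^{n+1/2},\qquad 0<r<\rho,$$

with $C$ independent of $n$.

Letting $n\to\infty$ gives $u=\sum u_k$ in $L^2$ on each sphere. Letting $r\to0$ shows that the $u_k$ are the terms of an asymptotic expansion of $u$, so they do not depend on $\rho$ or $\chi$.

By (9), $r^2\Delta(r^sM(s))=r^s\Phi(s)$. Taking residues at $s=k$ gives (6) with $\gamma=1$. Lemma 6(b) then gives $p\le k/2$. Finally,

$$u_{kp}=-\frac1{2\pi i\,p!}\oint_{|s-k|=\varepsilon}(s-k)^pM(s)\,ds.$$

Thus $\|u_{kp}\|_{H^2}\le C(k+1)\rho^{-k}\varepsilon^p/p!$ by (5) and (10). Since $\rho<R$ is arbitrary, the factor $k+1$ may be dropped.

**Step 4: complex dilations.** For $1<\tau\le2$, let $\mathcal A_\tau=\{1/\tau<|x|<\tau\}$. We have

$$\mathcal N^pu_k=r^k\sum_{q\ge0}\frac{(\log r)^q}{q!}\,(p+q)!\,u_{k,p+q}.$$

The $H^2(S)$ bound therefore gives

$$\|\mathcal N^pu_k\|_{H^2(\mathcal A_\tau)}\le C(k+1)^2(\tau/\rho)^k\varepsilon^p. \tag{11}$$

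For complex $\xi$ with $\tau|\xi|<R$, the following series converges in $H^2(\mathcal A_\tau)$, and by (6) it solves the stated equation:

$$U_p(\xi)=\sum_k\xi^k\mathcal N^pu_k,\qquad \Delta U_p(\xi)=\Big(\sum_j\xi^jV_j\Big)U_p(\xi). \tag{12}$$

The product of the two series converges absolutely, because $V_j:H^2(\mathcal A_\tau)\to L^2(\mathcal A_\tau)$ has norm $O((\tau/\rho)^j)$.

Given $\rho_0<R$, choose $\tau$ with $\tau\rho_0<R$. For $|\xi|=\rho_0$, the potential in (12) has the form required in Lemma 4, with uniformly bounded coefficients. Cover $S$ by finitely many small balls. Lemma 4 and (11) give $\|U_p(\xi)\|_{\operatorname{Lip}(S)}\le C\varepsilon^p$.

On $S$, the coefficient of $\xi^k$ in $U_p$ is $p!\,u_{kp}$. Cauchy's formula now gives the Lipschitz bound in (7). In particular, $u=\sum u_k$ pointwise.

**Step 5: parameters.** A holomorphic $L^2$-valued map that is locally bounded in Lipschitz norm is holomorphic in the supremum norm, by the Arzelà–Ascoli and Morera theorems. This applies to $v$ by Lemma 4. The formulas for $\hat f$, $M$ and $u_{kp}$ preserve holomorphy, and all constants above are locally uniform. Applying the same observation to $u_{kp}$ gives holomorphy in $C(S)$. ∎

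## 4. Proof of Theorem 1

Translate $x_0$ to $0$.

**(a)** If $0\notin Y$, then $r_Y(x)=|z_0+Px|$, where $P$ is an orthogonal projection and $|z_0|\ge R$. The Legendre expansion writes $1/r_Y$ as a sum of homogeneous polynomials, the $j$-th bounded by $|z_0|^{-j-1}$ on $S$. We may therefore absorb these planes into $a_0$, and (H) holds. Proposition 7 gives (2) and the bounds. Any series with these bounds is an asymptotic expansion as $r\to0$, which gives uniqueness.

**(b)** By Lemma 4, $\psi$ and $\nabla\psi$ are bounded on $\mathbb R^d$. Here $W_1=\sum c_Y/r_Y$, $W_2=c_0$, and all other $W_j$ vanish.

Fix $n\ge1$. Repeat Step 1 with $\varepsilon=\frac12$, $\rho=\sqrt n$, $\rho_1=2\rho$ and $\chi=\chi_0(r/\rho)$, where $\chi_0$ is fixed. All constants below are independent of $n$.

We have $|f|\le C\rho$, so $\|\hat f\|\le C\rho^{3/2-k}$ on $D_k$. By (4), (5), (8) and (9), we get $b_0,b_1\le C\rho^{5/2}$ and

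$$b_k\le C\big(k^{-1/2}b_{k-1}+k^{-1}b_{k-2}+\rho^{3/2-k}\big),\qquad k\ge2.$$

Put $\beta_k=\sqrt{k!}\,b_k$. For $k\le n$ we have $\sqrt{k!}\le\rho^k$, and hence

$$\beta_k\le C(\beta_{k-1}+\beta_{k-2}+\rho^{3/2}),\qquad 2\le k\le n.$$

Thus $\beta_n\le C_1^{n+1}$. The residue formula gives $p!\,\|\psi_{np}\|_{H^2}\le C_2^{n+1}/\sqrt{n!}$ for every $n$.

To pass to the Lipschitz norm, take $|\xi|=\sqrt n$ in (12). Uniformly in $p$,

$$\|U_p(\xi)\|_{L^2(\mathcal A_2)}\le\sum_k\frac{C_3^{k+1}n^{k/2}}{\sqrt{k!}}\le C_4^{n+1},$$

because $\sum_k t^k/\sqrt{k!}\le\sqrt2\,e^{t^2}$ for $t\geq0$.

The potential in (12) is now $\xi^2c_0+\xi\sum c_Y/r_Y$. Dilate each ball of radius $1/(2\sqrt n)$ centred on $S$ to radius 2. The coefficients become bounded independently of $n$, so Lemma 4 costs only a fixed power of $n$. Hence $\|U_p(\xi)\|_{\operatorname{Lip}(S)}\le C_5^{n+1}$. Cauchy's formula gives

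$$p!\,\|\psi_{np}\|_{\operatorname{Lip}(S)}\le C_5^{n+1}n^{-n/2}\le C_5^{n+1}/\sqrt{n!}.\qquad∎$$

## 5. Nested collisions

We prove Theorem 2 by induction, in a form that allows parameters. Let $\mathcal Y_0$ be a finite set of planes through $x_0$. A *family at $x_0$* consists of the following data, for $\lambda$ near a point $\lambda_0\in\mathbb C^m$:

* a holomorphic function $g(\lambda)$;
* a potential $V_\lambda=a_0(\lambda,x)+\sum_{Y\in\mathcal Y_0}a_Y(\lambda,x)/r_Y(x)$, whose coefficients are holomorphic near $(\lambda_0,x_0)\in\mathbb C^m\times\mathbb C^d$;
* a holomorphic map $\lambda\mapsto u_\lambda\in H^1(B)$, where $B$ is a ball about $x_0$, such that $\Delta u_\lambda=g(\lambda)V_\lambda u_\lambda$.

**Proposition 8.** *For every family and every $b\in\mathcal F$, there is a function $F$, holomorphic near $(\lambda_0,b,0)$, such that*

$$u_\lambda(x)=F\big(\lambda,\ \Theta(x),\ g(\lambda)^2\Lambda(x)\big)$$

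*whenever $x\notin\Sigma$ and $(\lambda,\Theta(x))$ is close to $(\lambda_0,b)$.*

Translate $x_0$ to $0$ and put $K=\bigcap\mathcal Y_0$. We first make the coupling, and the position along $K$, into independent complex parameters. The deformation used for this is due to Hunziker [Hu]; see also [J].

**Lemma 9.** *Let $\Gamma=|g(\lambda_0)|+1$. There are a ball $B'$ about $0$ and a holomorphic map $(\lambda,\gamma,y)\mapsto\tilde u\in H^1(B')$, defined for $\lambda$ near $\lambda_0$, $|\gamma|<2\Gamma$ and small $y\in K\otimes\mathbb C$, such that*

$$\Delta\tilde u=\gamma\Big(a_0(\lambda,y+x)+\sum_Y\frac{a_Y(\lambda,y+x)}{r_Y(x)}\Big)\tilde u. \tag{13}$$

*If $y$ is real and $\gamma=g(\lambda)$, then $\tilde u(x)=u_\lambda(y+x)$.*

*Proof.* Take a small ball $B_\delta\subset B$ and a real $\theta\in C_c^\infty(B_\delta)$ equal to 1 on $B'=B_{\delta/2}$. Put $T_y(x)=x+\theta(x)y$ and $J_y=DT_y$. Define

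$$V_{\lambda,y}(x)=a_0(\lambda,T_yx)+\sum_Y\frac{a_Y(\lambda,T_yx)}{r_Y(x)}.$$

The bilinear form

$$\int_{B_\delta}\Big(J_y^{-\mathsf T}\nabla\varphi\cdot J_y^{-\mathsf T}\nabla\varphi'+\gamma V_{\lambda,y}\,\varphi\varphi'\Big)\det J_y\,dx$$

defines an operator $\mathcal P:H^1(B_\delta)\to H^{-1}(B_\delta)$ that is holomorphic in $(\lambda,\gamma,y)$.

For $\varphi\in H_0^1(B_\delta)$, the Hardy and Poincaré inequalities give $\int|V_\lambda||\varphi|^2\le C\delta\int|\nabla\varphi|^2$. Choose first $\delta$ and then $y$ small. The restriction $\mathcal P_0$ of $\mathcal P$ to $H^1_0$ is then coercive, and hence invertible, for all $|\gamma|<2\Gamma$. Set

$$\tilde u=u_\lambda-\mathcal P_0^{-1}\mathcal Pu_\lambda.$$

This is holomorphic in the parameters. It is the unique solution of $\mathcal P\tilde u=0$ in $u_\lambda+H_0^1$. On $B'$ that equation is (13).

For small real $y\in K$, the map $T_y$ is a diffeomorphism of $B_\delta$. It is the identity near the boundary and preserves every $r_Y$. If also $\gamma=g(\lambda)$, then $u_\lambda\circ T_y$ solves the same Dirichlet problem, so it equals $\tilde u$. ∎

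**Lemma 10.** *There is a holomorphic map*

$$(\lambda,y,\xi,\eta)\mapsto U\in H^2(\mathcal A_2),$$

*defined near $(\lambda_0,0,0,0)$ in $\mathbb C^m\times(K\otimes\mathbb C)\times\mathbb C^2$, such that*

$$\Delta U=g(\lambda)\,\xi\,\Big(\xi a_0(\lambda,y+\xi x)+\sum_Y\frac{a_Y(\lambda,y+\xi x)}{r_Y(x)}\Big)U. \tag{14}$$

*For small real $y\in K$, small $\sigma>0$ and $x\in\mathcal A_2$,*

$$u_\lambda(y+\sigma x)=U\big(\lambda,\ y,\ \sigma,\ g(\lambda)^2\sigma^2\log\sigma;\ x\big). \tag{15}$$

*Proof.* On a small ball, the potential in (13) satisfies (H) uniformly in the parameters. Proposition 7 gives $\tilde u=\sum\tilde u_k$. Let $V_j$ be the homogeneous terms of the bracket in (13). They do not depend on $\gamma$, and $(\tilde u_k)$ is a formal solution with coupling $\gamma$.

By Lemma 6, the functions $\gamma^{-2p}\mathcal N^p\tilde u_k$ are holomorphic in $(\lambda,\gamma,y)$ and vanish for $k<2p$. By (11), their $H^2(\mathcal A_2)$ norms are at most $C^{k+1}$ on the circle $|\gamma|=\Gamma\ge1$. By the maximum principle the same bound holds inside the circle. Hence

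$$\sum_{p\ge0}\ \sum_{k\ge2p}\frac{\xi^{k-2p}\eta^p}{p!}\,\gamma^{-2p}\mathcal N^p\tilde u_k$$

converges uniformly in $H^2(\mathcal A_2)$ for small $\xi,\eta$. Define $U$ by setting $\gamma=g(\lambda)$.

As in (12), each inner sum solves the equation with potential $\gamma\sum_j\xi^jV_j$. This is immediate for $\gamma\xi\ne0$, and follows by continuity otherwise. This proves (14).

Taylor's formula in $\log r$ gives

$$\tilde u_k(\sigma x)=\sigma^k\sum_p\frac{(\log\sigma)^p}{p!}\,\mathcal N^p\tilde u_k(x).$$

Summing over $k$ and using Lemma 9 proves (15). ∎

*Proof of Proposition 8.* We use induction on $|\mathcal Y_0|$.

**At most one plane.** Suppose $\mathcal Y_0=\{Y\}$. Expand $u_\lambda=\sum u_k$ by Proposition 7, applied to the potential $gV_\lambda$. We claim that

$$u_k=P_k+r_YQ_{k-1},$$

where $P_k$ and $Q_{k-1}$ are homogeneous polynomials of the indicated degrees. Polynomials of negative degree are zero.

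If this holds below $k$, then (6) reads $\Delta u_k=P'+Q'/r_Y$, with $P'$ and $Q'$ homogeneous of degrees $k-2$ and $k-1$. We can solve $\Delta P=P'$ with $P$ homogeneous of degree $k$. Next consider the map

$$Q\mapsto r_Y\Delta(r_YQ)=2Q+2z_Y\cdot\nabla Q+r_Y^2\Delta Q$$

on homogeneous polynomials of degree $k-1$. If $Q$ is in its kernel, then $r_YQ\in\mathcal E_k$ is a homogeneous polynomial of degree $k$, by Lemma 6(a). It also has parity $(-1)^{k-1}$, so $Q=0$. The map is therefore bijective, and we can solve $\Delta(r_YQ)=Q'/r_Y$. Applying Lemma 6(a) to $u_k-P-r_YQ$ proves the claim.

By parity, $P_k(x)=\frac12\big(u_k(x)+(-1)^ku_k(-x)\big)$. Thus $P_k$ and $Q_{k-1}$ are holomorphic in $\lambda$. By (7), they are bounded by $C^{k+1}$ on a fixed closed real cube disjoint from $Y$.

Bernstein's inequality for the growth of a polynomial off an interval, applied in each variable, gives a bound $C_1^{k+1}$ on the unit ball of $\mathbb C^d$. By homogeneity, $\sum P_k$ and $\sum Q_k$ converge to holomorphic functions near $(\lambda_0,0)$. So

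$$u_\lambda=\sum P_k+r_Y\sum Q_k$$

has the required form. If $\mathcal Y_0$ is empty, the same argument applies without the $Q$ terms.

**At least two planes.** Now $K\in\mathcal M$. For $x\notin\Sigma$ write

$$x=y+\sigma\omega,\qquad y\in K,\quad \sigma=r_K(x),\quad \omega=z_K(x)/r_K(x).$$

Let $\omega_0$ be the component of $b$ corresponding to $z_K/r_K$. It is a unit vector orthogonal to $K$. Hence

$$\mathcal Y'=\{Y\in\mathcal Y_0:\ \omega_0\in Y\}$$

is a proper subset of $\mathcal Y_0$.

Near $\omega_0$, the terms of (14) with $Y\notin\mathcal Y'$ are analytic. So $U$ is a family at $\omega_0$ with planes $\mathcal Y'$, parameter $\lambda'=(\lambda,y,\xi,\eta)$ and coupling $g'=g(\lambda)\xi$. We mark the objects attached to this family with primes.

We have $\mathcal L'\subset\mathcal L$ and $\mathcal M'\subset\mathcal M$. Every $L\in\mathcal L'$ strictly contains $K$, so $z_L(x)=\sigma z_L(\omega)$. Consequently $r_L(\omega)=r_L(x)/r_K(x)$, and the directions and ratios occurring in $\Theta'$ take the same values at $\omega$ as at $x$. Thus $\Theta'(\omega)$ is a subvector of $\Theta(x)$. The corresponding subvector $b'$ of $b$ belongs to $\mathcal F'$.

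Apply the induction hypothesis at $b'$ and use (15). For $(\lambda,\Theta(x))$ close to $(\lambda_0,b)$, we get

$$u_\lambda(x)=F'\Big(\big(\lambda,\ y,\ r_K(x),\ g(\lambda)^2\Lambda_K(x)\big),\ \Theta'(\omega),\ g(\lambda)^2\sigma^2\Lambda'(\omega)\Big).$$

Here $y$ is a linear function of $x$. For $L\in\mathcal M'$,

$$\sigma^2\Lambda'_L(\omega)=r_L(x)^2\log\frac{r_L(x)}{r_K(x)}=\Lambda_L(x)-\Big(\frac{r_L(x)}{r_K(x)}\Big)^2\Lambda_K(x).$$

So the arguments of $F'$ are polynomials in $\lambda$, $\Theta(x)$ and $g(\lambda)^2\Lambda(x)$. This polynomial map sends $(\lambda_0,b,0)$ to $((\lambda_0,0,0,0),b',0)$, near which $F'$ is holomorphic. The composition is the required $F$. ∎

*Proof of Theorem 2.* Absorb the planes not containing $x_0$ into $a_0$, and apply Proposition 8 with no parameters and $g=1$. Finitely many of the resulting neighbourhoods cover the compact set $\mathcal F$. By the definition of $\mathcal F$, their union contains $\Theta(x)$ for all $x\notin\Sigma$ close to $x_0$. ∎

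*Proof of Corollary 3.* The structure $\mathbb R_{\rm an,exp}$ is generated over the real field by $\exp$ and by restrictions of analytic functions to compact boxes. It is o-minimal and has analytic cell decomposition [DM].

The maps $\Theta$ and $\Lambda$ are definable. So are the real and imaginary parts of each $F_b$ on a small compact real box. By Theorem 2, $\psi$ is definable off $\Sigma$ near each point of $\Omega$. Since $\psi$ is continuous, taking the closure of its graph removes the exception $\Sigma$. Finitely many such neighbourhoods cover a closed ball. The statement about nodal sets follows from analytic cell decomposition. ∎
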